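\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hh}{\hat h}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title[Totally geodesic submanifolds of Einstein manifolds]{Totally geodesic submanifolds of complete Einstein manifolds and horizons of black holes}
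\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed Riemannian manifolds are totally geodesic submanifolds of complete Einstein manifolds. They are exactly the real analytic ones, and codimension two always suffices. We also characterize the complete totally geodesic submanifolds of complete Einstein manifolds with bounded curvature; every homogeneous space is one. In Lorentzian signature the same construction shows that every closed analytic Riemannian manifold is the horizon of a static vacuum black hole with negative cosmological constant and conformally compact exterior. The ambient metrics are given by the solution of a Cauchy problem, which we solve for all time. An appendix shows that the ambient manifold cannot in general be closed.
\end{abstract}

\maketitle

\section{Introduction}

A metric $G$ is \emph{Einstein} if $\Ric=\lambda G$ for a constant $\lambda$. By Nash's theorem every Riemannian manifold embeds isometrically in an Einstein manifold, namely a Euclidean space. Such an embedding says nothing about Einstein metrics, since all the curvature comes from the second fundamental form. This paper is about the opposite case: \emph{which Riemannian manifolds are totally geodesic submanifolds of complete Einstein manifolds?} Throughout, $(M^n,g)$ is connected and $n\geq2$.

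Without completeness a great deal is known. By the Campbell--Magaard theorem and its extension in \cite{DR}, an analytic metric is locally induced on a hypersurface of an Einstein manifold. Koiso \cite{Koiso} showed that an analytic metric of constant scalar curvature is induced on a totally geodesic hypersurface. Totally geodesic embeddings in Ricci flat K\"ahler manifolds were given by Bryant \cite{Bryant}, Feix \cite{Feix} and Bielawski \cite{Bielawski}. In general relativity, Moncrief \cite{Moncrief} and Kr\"oncke--Petersen \cite{KP} constructed vacuum metrics near a Killing horizon from analytic data on the horizon. All of these results produce a thin neighborhood of the submanifold. In Riemannian signature the Cauchy problem behind them is ill posed, and its solutions are not expected to extend far, see \cite[Section 3]{Anderson}.

Complete examples with a prescribed metric $g$ have needed $g$ to be special. If $g$ is Einstein, there are explicit metrics on $M\times\R^2$, see \cite{Birmingham} and \cite[Example 2.3]{Anderson}. Cohomogeneity one methods give more examples \cite{Bohm}. Cadeau and Woolgar \cite{CW} studied which of Thurston's geometries are horizons of five-dimensional static black holes and found examples for Nil and Sol; Hervik \cite{Hervik} treated further solvable groups. Anderson, Chru\'sciel and Delay \cite{ACD} deformed the explicit solutions by prescribing the metric at infinity, which leaves the metric on the horizon as an unknown. Our first result removes all structural assumptions.

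\begin{thm}\label{thm:closed}
A closed Riemannian manifold is isometric to a totally geodesic submanifold of a complete Einstein manifold if and only if its metric is real analytic. In that case the codimension can be taken to be two.
\end{thm}

\begin{rem}
The codimension is optimal, since the Gauss equation forces a totally geodesic hypersurface of an Einstein manifold to have constant scalar curvature. The word ``complete'' cannot be replaced by ``closed'', see Proposition \ref{prop:app}.
\end{rem}

We can also prescribe the normal bundle and its connection. A metric $G$ on the interior of a compact manifold is \emph{conformally compact} if $\rho^2G$ extends to a $C^2$ metric on the closure, where $\rho$ is a defining function of the boundary. The conformal class induced on the boundary is the \emph{conformal infinity}.

\begin{thm}\label{thm:bundle}
Let $(M,g)$ be closed and real analytic. Let $V\to M$ be an oriented Euclidean plane bundle with a metric connection whose curvature form is real analytic. There is $\lambda_0<0$ such that, for every $\lambda\leq\lambda_0$, the total space of $V$ carries a complete, conformally compact, rotation invariant metric $G$ with $\Ric=\lambda G$ for which the zero section is totally geodesic, has induced metric $g$, and has the given normal connection.
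\end{thm}

When $M$ is not compact, analyticity has to hold uniformly.

\begin{thm}\label{thm:complete}
For a complete Riemannian manifold $(M^n,g)$ the following are equivalent.
\begin{enumerate}
\item There is $K>0$ with $|\nabla^k\Rm|\leq K^{k+2}\,k!$ for all $k\geq0$.
\item $(M,g)$ is isometric to a totally geodesic submanifold of a complete Einstein manifold with bounded curvature.
\item For every sufficiently negative $\lambda$ there is a complete $\mathrm O(2)$-invariant metric $G$ on $M\times\R^2$ with bounded curvature and $\Ric=\lambda G$, such that $M\times\{0\}$ is totally geodesic with induced metric $g$, and $\Psi\times\mathrm{id}$ is an isometry of $G$ for every isometry $\Psi$ of $g$.
\end{enumerate}
In (3) one can take any $\lambda\leq-c_nK^2$, where $c_n$ depends only on $n$.
\end{thm}

\begin{cor}\label{cor:hom}
Every homogeneous Riemannian manifold is a totally geodesic singular orbit, of codimension two, in a complete Einstein manifold of cohomogeneity one.
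\end{cor}

The construction is insensitive to the sign of the metric along the rotation. It therefore also settles which closed analytic manifolds are horizons when the cosmological constant is allowed to be very negative.

\begin{thm}\label{thm:bh}
Let $(M,g)$ be closed and real analytic and let $\alpha$ be an analytic one-form on $M$. For every sufficiently negative $\lambda$ there is a Lorentzian $(n+2)$-manifold with $\Ric=\lambda G$ and a Killing field $\xi$ with the following properties.
\begin{enumerate}
\item $\xi$ has a bifurcate Killing horizon. The bifurcation surface is isometric to $(M,g)$ and has normal connection form $\alpha$.
\item $\xi$ is timelike on the whole exterior region $\R\times(0,\infty)\times M$, whose slices $\{\theta\}\times(0,\infty)\times M$ are spacelike.
\item The exterior has a $C^2$ conformal completion with timelike boundary $\R\times M$.
\end{enumerate}
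If $\alpha=0$, then the exterior is static.
\end{thm}

In particular every closed three-manifold, with any analytic metric, is the horizon of a five-dimensional static black hole. This covers all eight geometries at once.

Our construction resembles the \emph{one-dimensional extension} of He, Petersen and Wylie \cite{HPW}. They add to a homogeneous space one direction along which the metric expands by a derivation, and they take warped products over the result. This gives an Einstein metric when the space is a normal semi-algebraic Ricci soliton. We also have an added direction and a warping function but let the shape operator vary, so that the Einstein equation becomes a Cauchy problem. The warped fiber is a circle, which closes up the extension at the end where it would otherwise contract. At the other end the metric on $M$ grows like $e^{2t}$, so each derivative along $M$ comes with a factor $e^{-t}$. This factor is integrable. Hence the solution uses up only a finite amount of its radius of analyticity on the whole half-line, and that amount is small when $\lambda$ is very negative.

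\begin{rem}
Several ingredients are borrowed. The model solution is the planar black hole, or AdS soliton \cite{HM}. Formal long wavelength expansions around it are familiar from the fluid/gravity correspondence \cite{BHMR}. The integrability of $e^{-t}$ is also what localizes the stability problem for expanding spacetimes \cite{Ringstrom}. Our norms are of Nagumo's type, as in Walter's proof of the Cauchy--Kovalevskaya theorem \cite{Walter}. The use of the Bianchi identity at a singular orbit follows a standard pattern, compare \cite{EW}.
\end{rem}

\begin{rem}
We make no claim when $|\lambda|$ is small compared with $K^2$. Nor do we decide which metrics are totally geodesic in complete Ricci flat manifolds, or which non-compact ones occur if the ambient curvature is allowed to be unbounded.
\end{rem}

Section 2 contains the facts we need on analytic metrics, the curvature of an extension, and the model solution. In section 3 we solve the Cauchy problem over a coordinate ball for all time. In section 4 we patch these solutions and prove the four theorems. Section 5 specializes to homogeneous spaces and warped products. Closed ambient manifolds are the subject of the appendix.

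\section{Preliminaries}

We first give a quantitative form of analyticity. We then write the Einstein equation for a warped extension as an evolution equation, and describe its solution over a flat space. From now on
\[
N=n+1 .
\]
Matrices are measured in the operator norm.

\subsection{The analytic radius}

\begin{definition}
A complete manifold $(M^n,g)$ has \emph{analytic radius at least $r$} if, for each $p\in M$ and each orthonormal basis of $T_pM$, the matrix of $\exp_p^*g$ extends holomorphically to $\{z\in\C^n:|z|<r\}$ and stays within $\frac12$ of the identity matrix $I$ there.
\end{definition}

Replacing $g$ by $c^2g$ multiplies $r$ by $c$. A closed analytic manifold has positive analytic radius, because the exponential map is analytic and the orthonormal frame bundle is compact. So does a homogeneous manifold, because it is analytic and all its points are equivalent.

\begin{lem}\label{lem:radius}
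If $(M,g)$ is complete and $|\nabla^k\Rm|\leq K^{k+2}k!$ for all $k$, then its analytic radius is at least $1/(4K)$.
\end{lem}

\begin{proof}
For $x\in T_pM$ let $\mathcal R(x)$ be the Jacobi operator of the geodesic $s\mapsto\exp_p(sx)$ at $s=1$, parallel translated back to $p$. For $K|x|<1$, Taylor's theorem along this geodesic gives
\[
\mathcal R(x)=\sum_{k\geq0}\frac1{k!}\big(\nabla^k_{x,\dots,x}\Rm\big)(\cdot,x)x .
\]
The series converges for complex $z$ with $K|z|<1$, and $|\mathcal R(z)|\leq K^2|z|^2/(1-K|z|)$. Let $Y(s,z)$ solve
\[
\partial_s^2Y+s^{-2}\mathcal R(sz)Y=0,\qquad Y(0,z)=0,\qquad \partial_sY(0,z)=I .
\]
It is holomorphic in $z$, and the matrix of $\exp_p^*g$ at a real point $x$ is $Y(1,x)^TY(1,x)$. For $|z|\leq1/(4K)$ and $s\leq 1$ the coefficient of $Y$ has norm at most $\frac1{12}$. Hence $|Y(1,z)-I|\leq\frac1{10}$, and the claim follows.
\end{proof}

In the other direction we use Bando's estimate \cite{Bando} in the local form due to Kotschwar.

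\begin{thm}[\cite{Kotschwar}]\label{thm:bando}
Let $G(s)$, $0\leq s\leq T$, be a Ricci flow with $|\Rm|\leq\Lambda$ on an open set that compactly contains the ball $B_{G(0)}(p,3)$. There are $C,\tau>0$, depending only on $T$, $\Lambda$ and the dimension, such that
\[
s^{k/2}|\nabla^k\Rm|(p,s)\leq C^{k+1}(k+1)!\qquad\text{for all }k\geq0,\ 0\leq s\leq\tau .
\]
\end{thm}

\subsection{Warped one-dimensional extensions}

Let $U\subset\R^n$ be open and fix a sign $\sigma=\pm1$. Given a metric $h$, a positive function $f$ and a one-form $A$ on $U$, all depending on $t>0$, we consider
\begin{equation}\label{eqn:G}
G=dt^2+\sigma f^2(d\theta+A)^2+h .
\end{equation}
Here $\theta\in\R/2\pi\mathbb Z$ if $\sigma=1$, and $\theta\in\R$ if $\sigma=-1$. A prime denotes $\partial_t$. All other differential operators act along $U$ with $t$ fixed. Put
\[
L=\tfrac12h^{-1}h',\qquad H=\tr L+\frac{f'}f,\qquad B=A',\qquad F=dA .
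\]
Thus $H$ is the mean curvature of the level sets of $t$. We write $(F\circ F)_{ij}=h^{kl}F_{ik}F_{jl}$ and $(\dv F)_j=\nabla^kF_{kj}$. In the extensions of \cite{HPW} the endomorphism $L$ is a constant multiple of the symmetric part of the derivation. The next lemma takes the place of their formula for the Ricci tensor.

\begin{lem}\label{lem:ricci}
The tensor $E=\Ric_G+NG$ restricts to zero on the level sets of $t$ if and only if
\begin{align}
L'+HL&=h^{-1}\Big(\Ric_h-\frac{\Hess f}{f}-\frac\sigma2f^2\,(F\circ F+B\otimes B)\Big)+NI,\label{eqn:L}\\
H'+H^2&=\scal_h-\frac{2\Delta f}{f}-\frac\sigma4f^2\tr_h(F\circ F)+N^2,\label{eqn:H}\\
B'+\Big(H+\frac{2f'}f\Big)B-2B\circ L&=-f^{-3}\dv(f^3F).\label{eqn:B}
\end{align}
\end{lem}

\begin{proof}
Let $\bar g=dt^2+h$ and $\bar F=dt\wedge B+F$, and let bars refer to $\bar g$. For horizontal lifts $X,Y$ and $\xi=\partial_\theta$, the Kaluza--Klein formulas read
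\begin{align*}
\Ric_G(X,Y)&=\overline{\Ric}(X,Y)-f^{-1}\overline{\Hess}f(X,Y)-\tfrac\sigma2f^2\langle i_X\bar F,i_Y\bar F\rangle,\\
\Ric_G(\xi,\xi)/G(\xi,\xi)&=-f^{-1}\bar\Delta f+\tfrac\sigma4f^2\bar F_{ab}\bar F^{ab},
\end{align*}
and $\Ric_G(\xi,X)$ is a nonzero multiple of $\overline{\dv}(f^3\bar F)(X)$. By the Gauss and radial curvature equations, the restriction of $\overline{\Ric}$ to $TU$ is $\Ric_h-h\,(L'+(\tr L)L)$. The restriction of $\overline{\Hess}f$ is $\Hess f+f'hL$. So the horizontal block of $E$ vanishes exactly when \eqref{eqn:L} holds. With $\ell=f'/f$, the vertical block vanishes exactly when
\[
\ell'+H\ell=-f^{-1}\Delta f+\tfrac\sigma4f^2\big(\tr_h(F\circ F)+2|B|^2\big)+N .
\]
The sum of this equation and the trace of \eqref{eqn:L} is \eqref{eqn:H}. Finally, the mixed block vanishes exactly when
\[
\big(f^3\sqrt{\det h}\;h^{ij}B_j\big)'+\partial_k\big(f^3\sqrt{\det h}\;F^{ki}\big)=0,
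\]
which is \eqref{eqn:B}.
\end{proof}

\begin{definition}
A triple $(h,f,A)$ is \emph{admissible} if it is real analytic on $\R\times U$, the metric $h$ and the form $A$ are even in $t$, and $f$ is odd in $t$, positive for $t>0$, and satisfies $f'=1$ at $t=0$.
\end{definition}

For admissible triples the remaining components of the Einstein equation come for free.

\begin{lem}\label{lem:axis}
Let $(h,f,A)$ be admissible. Put $y=(t\cos\theta,t\sin\theta)$ if $\sigma=1$, and $y=(t\cosh\theta,t\sinh\theta)$ if $\sigma=-1$. Then $G$ extends analytically to a neighborhood of $\{y=0\}$. This submanifold is totally geodesic, with induced metric $h|_{t=0}$ and normal connection form $A|_{t=0}$. If \eqref{eqn:L}--\eqref{eqn:B} hold, then $\Ric_G=-NG$.
\end{lem}

\begin{proof}
We have $t^2=y_1^2+\sigma y_2^2$ and $t^2d\theta=\Theta$, where $\Theta=y_1dy_2-y_2dy_1$. Therefore
\begin{equation}\label{eqn:cart}
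G=dy_1^2+\sigma\,dy_2^2+\sigma\Big(\frac{f^2-t^2}{t^4}\,\Theta^2+\frac{2f^2}{t^2}\,\Theta A+f^2A^2\Big)+h .
\end{equation}
All coefficients are even analytic functions of $t$, hence analytic functions of $t^2$. The submanifold $\{y=0\}$ is the fixed set of the isometry $y\mapsto-y$. Its metric and normal connection are given by the terms of order zero and one in $y$.

Now assume \eqref{eqn:L}--\eqref{eqn:B}. Let $e=E(\partial_t,\partial_t)$, and let $\omega$ be the restriction of $E(\partial_t,\cdot)$ to the level sets $\Sigma$ of $t$. By \eqref{eqn:cart}, the function $e$ and the components of $\omega$ in the coordinates $(x,\theta)$ are analytic on $\R\times U$. By Lemma \ref{lem:ricci} we have $\tr E=e$, and the Bianchi identity $\dv_G E=\frac12d\tr E$ becomes
\[
e'+2He=-2\dv_\Sigma\omega,\qquad\omega'+H\omega=\tfrac12\,de .
\]
Here $H-1/t$ is analytic. The operator
\[
\dv_\Sigma\omega=\frac1{f\sqrt{\det h}}\,\partial_i\Big(f\sqrt{\det h}\;h^{ij}(\omega_j-A_j\omega_\theta)\Big)
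\]
has coefficients that are analytic at $t=0$, because $f/t$ is analytic and positive. Expand $e=\sum e_kt^k$ and $\omega=\sum\omega_kt^k$, and suppose that the coefficients of order less than $k$ vanish on $U$. The terms of order $t^{k-1}$ give $(k+2)e_k=0$ and $(k+1)\omega_k=0$. By induction all coefficients vanish, so $E=0$ by analyticity.
\end{proof}

\subsection{The model}

Define
\begin{equation}\label{eqn:model}
a=\cosh^{2/N}\Big(\frac{Nt}2\Big),\qquad\beta=\frac2N\tanh\Big(\frac{Nt}2\Big),\qquad b=a\beta,\qquad J=a^nb=\frac{\sinh(Nt)}N .
\end{equation}
Since $a'/a=\tanh(Nt/2)$, we have
\begin{equation}\label{eqn:modelode}
\Big(\frac{a'}a\Big)'+\frac{J'}J\frac{a'}a=N,\qquad\Big(\frac{J'}J\Big)'+\Big(\frac{J'}J\Big)^2=N^2 .
\end{equation}
So for a flat metric $g$ the triple $(a^2g,b,0)$ is an admissible solution of \eqref{eqn:L}--\eqref{eqn:B}. As $t\to\infty$ it approaches the extension of a flat space by the identity derivation, which is hyperbolic.

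We will use the integrating factors
\[
J_1=J^2,\qquad J_2=J,\qquad J_3=J\beta^2 .
\]
All these functions are holomorphic on the strip $S=\{t\in\C:|\operatorname{Im}t|<\pi/(2N)\}$. On $S$ the quotient $a'/a$ is bounded and, up to factors depending only on $n$,
\[
|a|\asymp e^{|t|},\qquad|\beta|\asymp\min\{|t|,1\},\qquad|J|\asymp\min\{|t|,1\}\,e^{N|t|}.
\]
This follows from $|\sinh(u+iv)|^2=\sinh^2u+\sin^2v$ and $|\cosh(u+iv)|^2=\sinh^2u+\cos^2v$. In particular
\begin{equation}\label{eqn:kernel}
\Big|\frac{J_i(st)}{J_i(t)}\Big|\leq Ce^{-N(1-s)|t|}\qquad\text{for }t\in S,\ 0\leq s\leq1,\ i=1,2,3 .
\end{equation}

\section{Solving the Cauchy problem for all time}

The main result of this section is local on $M$ and global in $t$. Constants called $C$ depend only on $n$.

\begin{prop}\label{prop:local}
There is $\eps_0>0$, depending only on $n$, with the following property. Let $g$ be a holomorphic symmetric matrix and $\alpha$ a holomorphic one-form on $\{z\in\C^n:|z|<2\}$, both real at real points, with $|g-I|\leq\frac12$ and $|\alpha|\leq1$. Let $0<\eps\leq\eps_0$. Then \eqref{eqn:L}--\eqref{eqn:B} has an admissible solution on $\R\times\{|x|<\frac12\}$ of the form
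\begin{equation}\label{eqn:ansatz}
h=\eps^{-2}a^2\hh,\qquad f=be^{\varphi},\qquad\text{with }(\hh,\varphi,A)=(g,0,\alpha)\text{ at }t=0 .
\end{equation}
For $|x|\leq\frac18$ and every $k\geq 0$,
\begin{equation}\label{eqn:est}
\big|\partial_{t,x}^k(\hh-g,\varphi,A-\alpha)\big|\leq C_k\eps^2,\qquad\big|\partial_{t,x}^k(\hh',\varphi',A')\big|\leq C_k\eps^2e^{-|t|},
\end{equation}
where $C_k$ depends only on $n$ and $k$. If $\alpha=0$, then $A=0$.
\end{prop}

\subsection{The equations for the perturbation}

Substitute \eqref{eqn:ansatz} and set
\[
\psi=\varphi+\tfrac12\log\det\hh-\tfrac12\log\det g,\qquad w=\psi',\qquad p=\tfrac12\hh' .
\]
Then
\[
L=\frac{a'}aI+\hh^{-1}p,\qquad H=\frac{J'}J+w,\qquad\varphi'=w-\tr_{\hh}p .
\]
Using \eqref{eqn:modelode}, equations \eqref{eqn:H}, \eqref{eqn:L} and \eqref{eqn:B} become, in this order,
\begin{equation}\label{eqn:system}
\begin{aligned}
J_1^{-1}(J_1w)'&=\eps^2a^{-2}P_1+Q_1,\\
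J_2^{-1}(J_2\,p)'&=\eps^2a^{-2}P_2+Q_2-\frac{a'}a\,w\hh,\\
J_3^{-1}(J_3B)'&=\eps^2a^{-2}P_3+Q_3 .
\end{aligned}
\end{equation}
Here, with all operations now taken with respect to $\hh$,
\begin{align*}
P_1&=\scal-2\Delta\varphi-2|d\varphi|^2-\tfrac\sigma4\eps^2\beta^2e^{2\varphi}\tr(F\circ F),\\
P_2&=\Ric-\Hess\varphi-d\varphi\otimes d\varphi-\tfrac\sigma2\eps^2\beta^2e^{2\varphi}F\circ F,\\
P_3&=-\dv F-3\,i_{\nabla\varphi}F,
\end{align*}
and
\begin{align*}
Q_1&=-w^2,\\
Q_2&=-wp+2p\hh^{-1}p-\tfrac\sigma2\eps^2\beta^2e^{2\varphi}B\otimes B,\\
Q_3&=(2\tr p-3w)B+2p\hh^{-1}B .
\end{align*}

We regard $X=(w,p,B)$ as the unknown. It determines $Z=(\psi,\hh,A,g)$ by
\begin{equation}\label{eqn:Z}
\psi=\int_0^tw,\qquad\hh=g+2\int_0^tp,\qquad A=\alpha+\int_0^tB .
\end{equation}
For complex matrices with $|\hh-I|<1$ we read $\log\det\hh$ as $\tr\log\hh$. Only the following structure of the equations matters, where $\partial$ denotes derivatives in $z$.
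\begin{itemize}
\item[($*$)] Each $P_i$ is a sum of terms $c\,\partial^2Z$ and $c\,\partial Z\,\partial Z$, and each $Q_i$ is a sum of terms $c\,XX$. The coefficients $c=c(t,\psi,\hh,g)$ are holomorphic and even in $t$. They are bounded by $C$, together with their first derivatives in $(\psi,\hh)$, on the set where $t\in S$, $|\psi|\leq1$, $|\hh-I|\leq\frac34$, $|g-I|\leq\frac12$ and $\eps\leq1$.
\end{itemize}

\begin{lem}\label{lem:unique}
An admissible solution of \eqref{eqn:L}--\eqref{eqn:B} is determined by the values of $h$ and $A$ at $t=0$.
\end{lem}

\begin{proof}
Write the solution as in \eqref{eqn:ansatz} with $\eps=1$. Then $X$ is odd in $t$ and solves \eqref{eqn:system}. The functions $J_i'/J_i-m_i/t$ are analytic, where $(m_1,m_2,m_3)=(2,1,3)$. For $k\geq1$, compare the terms of order $t^{k-1}$ in the $i$-th equation. They express $k+m_i$ times the $k$-th Taylor coefficient of the $i$-th unknown through the initial data, the Taylor coefficients of $X$ of order less than $k$, and their $x$-derivatives. So the Taylor series of $X$ in $t$ is determined.
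\end{proof}

\subsection{Estimates on a slowly shrinking domain}

Let
\[
\delta(t,z)=\tfrac12+\tfrac12e^{-|t|}-|z|,\qquad\Omega=\{(t,z)\in S\times\C^n:\delta(t,z)>0\}.
\]
The slices of $\Omega$ shrink as $|t|$ grows, but all of them contain $\{|z|\leq\frac12\}$. If $(t,z)\in\Omega$, then $(st,z)\in\Omega$ for $0\leq s\leq1$. For holomorphic $\Phi$ on $\Omega$ put
\[
\norm{\Phi}_{\mu,\nu}=\sup_\Omega e^{\mu|t|}\delta^\nu|\Phi| .
\]
Integrating along line segments, define
\[
(\mathcal I\Phi)(t,z)=\int_0^t\Phi(s,z)\,ds,\qquad(\mathcal K_i\Phi)(t,z)=t\int_0^1\frac{J_i(st)}{J_i(t)}\,\Phi(st,z)\,ds .
\]
Both are holomorphic on $\Omega$, and $J_i^{-1}(J_i\mathcal K_i\Phi)'=\Phi$. The operator $\mathcal I$ reverses parity in $t$, and so does $\mathcal K_i$.

\begin{lem}\label{lem:est}
We have
\begin{align}
\norm{\mathcal I\Phi}_{0,0}+\norm{\partial\,\mathcal I\Phi}_{0,1/2}+\norm{\partial^2\mathcal I\Phi}_{0,3/2}&\leq C\norm{\Phi}_{1,1/2},\label{eqn:I}\\
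\norm{\mathcal K_i\Phi}_{1,1/2}&\leq C\norm{\Phi}_{2,3/2},\label{eqn:K1}\\
\norm{\mathcal K_i\Phi}_{1,1/2}&\leq C\norm{\Phi}_{1,1/2}.\label{eqn:K2}
\end{align}
\end{lem}

\begin{proof}
Cauchy's estimate on the ball of radius $\delta/2$ about $z$, with $t$ fixed, gives
\[
\norm{\partial\Phi}_{1,3/2}+\norm{\partial^2\Phi}_{1,5/2}\leq C\norm{\Phi}_{1,1/2}.
\]
Fix $(t,z)\in\Omega$ and let $\tau=|t|$. At distance $s$ from $0$ along the segment from $0$ to $t$, the function $\delta$ equals $\delta_s=\frac12+\frac12e^{-s}-|z|$. We have $0<\delta_\tau\leq\delta_s\leq1$ and $d\delta_s=-\frac12e^{-s}ds$. Hence
\begin{equation}\label{eqn:int}
\int_0^\tau e^{-s}\delta_s^{-1/2}ds\leq4,\qquad\int_0^\tau e^{-s}\delta_s^{-\nu}ds\leq\frac2{\nu-1}\,\delta_\tau^{1-\nu}\quad\text{for }\nu>1 .
\end{equation}
Since $\partial$ commutes with $\mathcal I$, this proves \eqref{eqn:I}. By \eqref{eqn:kernel},
\[
|\mathcal K_i\Phi|(t,z)\leq C\int_0^\tau e^{-N(\tau-s)}\,|\Phi(st/\tau,z)|\,ds .
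\]
Now \eqref{eqn:K1} follows from $e^{-N(\tau-s)}e^{-2s}\leq e^{-\tau}e^{-s}$ and \eqref{eqn:int} with $\nu=\frac32$. Estimate \eqref{eqn:K2} follows from $\delta_s\geq\delta_\tau$ and $\int_0^\tau e^{-N(\tau-s)}e^{-s}ds\leq e^{-\tau}$.
\end{proof}

\begin{rem}
The operators $P_i$ lose two derivatives, and each of $\mathcal I$ and $\mathcal K_i$ regains one. By \eqref{eqn:int} the gain is uniform up to $t=\infty$. This is where the exponential growth of $a$ is used.
\end{rem}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\mathcal X$ be the real Banach space of triples $X=(w,p,B)$ that are holomorphic on $\Omega$, odd in $t$ and real at real points, with $p$ symmetric and
\[
\norm X=\norm X_{1,1/2}<\infty .
\]
Let $\mathcal X_\eta$ be its closed ball of radius $\eta\leq 1$. By Cauchy's estimate the derivatives of $g$ and $\alpha$ are bounded on $\{|z|\leq1\}$.

Let $X,\bar X\in\mathcal X_\eta$, and define $Z,\bar Z$ by \eqref{eqn:Z}. These are even in $t$. By \eqref{eqn:I}, for small $\eta$ they take values in the set described in $(*)$, and
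\begin{gather*}
\norm{\partial Z}_{0,1/2}+\norm{\partial^2Z}_{0,3/2}\leq C,\\
\norm{Z-\bar Z}_{0,0}+\norm{\partial(Z-\bar Z)}_{0,1/2}+\norm{\partial^2(Z-\bar Z)}_{0,3/2}\leq C\norm{X-\bar X}.
\end{gather*}
Put $R_i(X)=\eps^2a^{-2}P_i+Q_i$, which is even in $t$. Using $(*)$, $|a|^{-2}\leq Ce^{-2|t|}$ and $\delta^{-1}\leq\delta^{-3/2}$, we obtain
\begin{equation}\label{eqn:R}
\begin{aligned}
\norm{R_i(X)}_{2,3/2}&\leq C(\eps^2+\eta^2),\\
\norm{R_i(X)-R_i(\bar X)}_{2,3/2}&\leq C(\eps^2+\eta)\norm{X-\bar X}.
\end{aligned}
\end{equation}

Define $\mathcal T(X)=(\tilde w,\tilde p,\tilde B)\in\mathcal X$ by
\[
\tilde w=\mathcal K_1R_1(X),\qquad\tilde p=\mathcal K_2R_2(X)-\mathcal K_2\Big(\frac{a'}a\,\tilde w\,\hh\Big),\qquad\tilde B=\mathcal K_3R_3(X).
\]
Note that the linear term in the second equation is evaluated on $\tilde w$ and not on $w$. We apply \eqref{eqn:K1} and \eqref{eqn:R} to the terms $\mathcal K_iR_i$, and then \eqref{eqn:K2} to the remaining term. This gives a constant $C_*$, depending only on $n$, such that
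\[
\norm{\mathcal T(X)}\leq C_*(\eps^2+\eta^2),\qquad\norm{\mathcal T(X)-\mathcal T(\bar X)}\leq C_*(\eps^2+\eta)\norm{X-\bar X}.
\]
Take $\eta=2C_*\eps^2$. If $\eps_0$ is small, then $\mathcal T$ is a contraction of $\mathcal X_\eta$. Its fixed point solves \eqref{eqn:system}.

At real points $\hh$ is real and within $\frac34$ of $I$, so it is positive definite. The triple \eqref{eqn:ansatz} is therefore an admissible solution on $\R\times\{|x|<\frac12\}$. On $S\times\{|z|\leq\frac14\}$ we have $\delta\geq\frac14$, so $|X|\leq C\eps^2e^{-|t|}$ there. Cauchy's estimates in $(t,z)$ and integration in $t$ give \eqref{eqn:est}. If $\alpha=0$, then $\mathcal T$ preserves the closed subset $\{B=0\}$, so the fixed point has $A=0$.
\end{proof}

\subsection{The behavior at infinity}

\begin{lem}\label{lem:infinity}
Let $\rho=e^{-t}$. For the solution in Proposition \ref{prop:local} and $|x|\leq\frac18$, the triple $(\hh,\varphi,A)$ is a $C^2$ function of $(\rho,x)$ up to $\rho=0$. Its boundary value $(\hh_\infty,\varphi_\infty,A_\infty)$ differs from $(g,0,\alpha)$ by $O(\eps^2)$ in every $C^k$ norm.
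\end{lem}

\begin{proof}
The last statement follows from \eqref{eqn:est}. Below, $t\geq1$ and each estimate also holds for all $x$-derivatives. Up to errors $O(e^{-Nt})$, the quotients $J_i'/J_i$ equal $2N$, $N$, $N$, the quotient $a'/a$ equals $1$, and $\beta$ and $e^{2t}a^{-2}$ are constant. Recall that $N\geq3$.

By \eqref{eqn:est}, $R_i=O(e^{-2t})$. So \eqref{eqn:system} gives first $w=O(e^{-2t})$ and then $p,B=O(e^{-2t})$. Hence $Z$ converges at the rate $e^{-2t}$, and $R_i=r_i(x)e^{-2t}+O(e^{-3t})$ for some smooth $r_i$. Integrating \eqref{eqn:system} once more, again starting with $w$, we find
\[
X=X_2(x)e^{-2t}+O(e^{-5t/2}),\qquad X'=-2X_2(x)e^{-2t}+O(e^{-5t/2}),
\]
where the second formula comes from inserting the first in \eqref{eqn:system}. Thus $\partial_\rho Z=-e^tZ'$, $\partial_\rho^2Z=e^{2t}(Z''+Z')$ and their $x$-derivatives converge uniformly as $t\to\infty$.
\end{proof}

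\section{Complete Einstein extensions}

We now patch the local solutions and prove the theorems of the introduction. If $\sigma=1$, let $V\to M$ be an oriented Euclidean plane bundle with a metric connection. If $\sigma=-1$, let $V$ be the product of $M$ with the Minkowski plane, with the connection given by a global one-form $\alpha$. In both cases $t$ and $\theta$ are polar coordinates on the fibers, as in Lemma \ref{lem:axis}.

We call these data \emph{normalized} if $(M,g)$ is complete with analytic radius at least $2$ and, for each $p\in M$, the pullback of the connection by $\exp_p$ has a potential $\alpha$ as in Proposition \ref{prop:local}. For $\sigma=-1$ we require this of the given form $\alpha$.

\begin{prop}\label{prop:global}
For normalized data and $0<\eps\leq\eps_0$ there is a metric $G$ of the form \eqref{eqn:G} with $\Ric_G=-NG$. It is defined on $V$ if $\sigma=1$, and on the wedge $\{y_1>|y_2|\}$ together with a neighborhood of the zero section if $\sigma=-1$. The zero section is totally geodesic, with metric $\eps^{-2}g$ and the given normal connection. Moreover, after decreasing $\eps_0$:
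\begin{enumerate}
\item If $\sigma=1$, then $G$ is complete and has bounded curvature.
\item If $M$ is closed, then $e^{-2t}G$ extends to a $C^2$ metric at $e^{-t}=0$, and the conformal class at infinity is that of
\begin{equation}\label{eqn:infinity}
\hh_\infty+\sigma\Big(\frac{2\eps}N\Big)^2e^{2\varphi_\infty}(d\theta+A_\infty)^2 .
\end{equation}
\item If $V=M\times\R^2$ with the trivial connection, then $A=0$ and $\Psi\times\mathrm{id}$ is an isometry of $G$ for every isometry $\Psi$ of $g$.
\end{enumerate}
\end{prop}

\begin{proof}
For each $p\in M$ apply Proposition \ref{prop:local} to $\exp_p^*g$ and the potential $\alpha$. Restrict the solution to a neighborhood of the origin on which $\exp_p$ is an embedding. The changes of coordinates between these neighborhoods are isometries of analytic metrics, so they are analytic. The changes of gauge have analytic differentials, so they are analytic too. Equations \eqref{eqn:L}--\eqref{eqn:B} are invariant under both kinds of change. By Lemma \ref{lem:unique} the local solutions agree on overlaps, so $\hh$, $\varphi$ and $A-\alpha$ are globally defined on $\R\times M$. Lemma \ref{lem:axis} gives the metric $G$ and the statements about the zero section. Lemma \ref{lem:unique} and the last statement of Proposition \ref{prop:local} give (3).

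Next we prove (1). Applying \eqref{eqn:est} at the center of each chart shows that $\hh\geq\frac12g$ on $M$ when $\eps_0$ is small. As $a\geq1$, this yields $G\geq dt^2+\frac12\eps^{-2}g$. So on a $G$-bounded set $t$ is bounded, and the projection of the set to $M$ is bounded. Since $g$ is complete, such a set has compact closure. Hence $G$ is complete.

To bound the curvature at a point over $p$ with $t=t_0$, work in the chart centered at $p$. If $t_0\leq1$, use the coordinates $(y,x/\eps)$ and formula \eqref{eqn:cart}. If $t_0\geq1$, use the coordinates $(t,e^{t_0}\theta,e^{t_0}x/\eps)$. By \eqref{eqn:model} and \eqref{eqn:est}, in both cases the matrix of $G$, its inverse, and its first two derivatives are bounded at that point, independently of $p$ and $t_0$.

For (2), let $\rho=e^{-t}$. Then
\[
\rho^2G=d\rho^2+(\rho a)^2\big(\sigma\beta^2e^{2\varphi}(d\theta+A)^2+\eps^{-2}\hh\big),
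\]
where
\[
\rho a=\Big(\frac{1+\rho^N}2\Big)^{2/N},\qquad\beta=\frac2N\cdot\frac{1-\rho^N}{1+\rho^N}.
\]
These functions are smooth and positive at $\rho=0$, so the claim follows from Lemma \ref{lem:infinity}.
\end{proof}

The metric $\eps^2G$ induces $g$ on the zero section and has Einstein constant $-N/\eps^2$. As $\eps$ ranges over $(0,\eps_0]$, this constant takes every value $\lambda\leq-N/\eps_0^2$.

\begin{proof}[Proof of Theorem \ref{thm:bundle}]
It suffices to prove the theorem for $c^2g$, for a single constant $c$. Let $F_0$ be the curvature form of the connection. By compactness, the coefficients of $\exp_p^*g$ and $\exp_p^*F_0$ extend holomorphically and boundedly to a complex ball whose radius does not depend on $p$. After replacing $g$ by $c^2g$ with $c$ large, the analytic radius is at least $2$, and the coefficients of $\exp_p^*F_0$ are $O(c^{-2})$ on $\{|z|<2\}$. In the radially parallel frame the potential is
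\[
\alpha(z)=\int_0^1s\,i_z(\exp_p^*F_0)(sz)\,ds .
\]
It is holomorphic and $O(c^{-2})$. So the data are normalized for large $c$, and Proposition \ref{prop:global} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
One direction is Theorem \ref{thm:bundle} for the trivial bundle. For the other, recall that an Einstein metric is analytic in normal coordinates \cite{DK}. In normal coordinates centered at one of its points, a totally geodesic submanifold is an open subset of a linear subspace. So the induced metric is analytic in its own normal coordinates, and these form an analytic atlas.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:complete}]
Assume (1). By Lemma \ref{lem:radius} the metric $64K^2g$ has analytic radius at least $2$. Apply Proposition \ref{prop:global} to it with the trivial connection, and scale back. Since $A=0$, the resulting metric is $\mathrm O(2)$-invariant. This proves (3) for all $\lambda\leq-64NK^2/\eps_0^2$. Clearly (3) implies (2).

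Assume (2), and let $G$ be the ambient metric, with Einstein constant $\lambda$. Then $(1-2\lambda s)G$ is a complete Ricci flow with bounded curvature for small $s\geq0$. Theorem \ref{thm:bando}, applied at every point and at one fixed time $s>0$, gives $|\nabla^k\Rm_G|\leq K^{k+2}k!$ for some $K$ and all $k$. Since $M$ is totally geodesic, $\nabla^k\Rm_g$ is the restriction of $\nabla^k\Rm_G$. This proves (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bh}]
Replace $g$ by $c^2g$ with $c$ large. The coefficients of $\exp_p^*\alpha$ are then holomorphic and $O(c^{-1})$ on $\{|z|<2\}$, so the data are normalized. Apply Proposition \ref{prop:global} with $\sigma=-1$, and let
\[
\xi=\partial_\theta=y_2\partial_{y_1}+y_1\partial_{y_2}.
\]
Formula \eqref{eqn:cart} is invariant under the flow of $\xi$. Since $M$ is closed, it therefore defines an analytic Lorentzian metric on $M\times\{y_1^2-y_2^2>-\kappa\}$ for some $\kappa>0$, and this metric is Einstein by analyticity. The field $\xi$ vanishes on $\{y=0\}$ and generates the null hypersurfaces $\{y_1=\pm y_2\}$. After rescaling, this is (1).

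On the exterior $\{y_1>|y_2|\}$ we have $G(\xi,\xi)=-f^2<0$. The level sets of $\theta$ carry the metric $dt^2+h-f^2A^2$. It is positive definite for small $\eps$, because
\[
f^2|A|_h^2=\eps^2\beta^2e^{2\varphi}|A|^2_{\hh}\leq C\eps^2 .
\]
This is (2). Statement (3) follows from \eqref{eqn:infinity}. If $\alpha=0$, then $A=0$, so $\xi$ is orthogonal to the level sets of $\theta$.
\end{proof}

\section{Homogeneous spaces and warped products}

In this section we record three consequences of the construction. The first two use the fact that isometries extend, and the third uses the formula for the conformal infinity.

\begin{proof}[Proof of Corollary \ref{cor:hom}]
A homogeneous manifold has positive analytic radius. So after scaling, Proposition \ref{prop:global} applies with the trivial connection. The group $\mathrm{Iso}(M,g)\times\mathrm O(2)$ acts by isometries on $M\times\R^2$, and its orbits are the level sets of $t$.
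\end{proof}

\begin{rem}
In \cite{HPW} a normal semi-algebraic Ricci soliton is embedded in a homogeneous Einstein manifold, with second fundamental form given by the soliton derivation. Corollary \ref{cor:hom} needs no equation for $g$ and makes the second fundamental form vanish. The price is one dimension of inhomogeneity.
\end{rem}

Following \cite{HPW}, a $k$-dimensional manifold is \emph{$(\lambda,k+m)$-Einstein} with warping function $W>0$ if $\Hess W=\frac Wm(\Ric-\lambda g)$.

\begin{cor}
Let $(M^n,g)$ satisfy the conditions of Theorem \ref{thm:complete} and let $m\geq1$ be an integer. Then $(M,g)$ is totally geodesic in a complete Einstein manifold of dimension $n+2+m$ of the form
\[
\big(M\times\R^2\times\R^m,\ G_m+W^2g_{\R^m}\big).
\]
In particular it is totally geodesic in the complete $(\lambda,(n+2)+m)$-Einstein manifold $(M\times\R^2,G_m)$, and it occurs in every codimension at least two.
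\end{cor}

\begin{proof}
The product $M\times\R^m$ also satisfies condition (1) of Theorem \ref{thm:complete}. The Einstein metric provided by (3) is invariant under the Euclidean group of $\R^m$, so it is a warped product of the stated form. The slices $M\times\R^2\times\{v\}$ are closed and totally geodesic, so $G_m$ is complete. The equation for $W$ is the horizontal part of the Einstein equation.
\end{proof}

A conformal infinity of positive scalar curvature is known to restrict the topology of the interior \cite{WY}. It puts no restriction on the closed totally geodesic submanifolds.

\begin{cor}
Every closed analytic Riemannian manifold is a totally geodesic submanifold, of codimension four, of a conformally compact Einstein manifold whose conformal infinity contains a metric of positive scalar curvature. If $\scal_g>0$, then codimension two suffices.
\end{cor}

\begin{proof}
The product of $M$ with a small round two-sphere has positive scalar curvature and contains $M$ as a totally geodesic submanifold. So we may assume $\scal_g>0$. With the trivial connection, the metric \eqref{eqn:infinity} has scalar curvature
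\[
\scal_{\hh_\infty}-2e^{-\varphi_\infty}\Delta e^{\varphi_\infty}=\scal_g+O(\eps^2)
\]
by Lemma \ref{lem:infinity}. This is positive for small $\eps$.
\end{proof}

\appendix

\section{Closed ambient manifolds}

Here we show that Theorem \ref{thm:closed} fails for closed Einstein manifolds. By the theorem of Myers it therefore also fails for positive Einstein constants.

We use Koiso's theorem on the premoduli space together with Ebin's slice theorem, see \cite[Chapter 12]{Besse}, in the following form. Let $G$ be an Einstein metric on a closed manifold. There is an integer $q$ such that, for every $r$, all Einstein metrics in some $C^\infty$ neighborhood of $G$ are isometric, up to scale, to members of a smooth $q$-dimensional family of $C^r$ metrics.

\begin{prop}\label{prop:app}
For every $n\geq2$ there is an analytic metric on $T^n$ that is not isometric to a totally geodesic submanifold of any closed Einstein manifold.
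\end{prop}

\begin{proof}
By taking products with flat tori we may assume $n=2$. For $c\in[-1,1]^{\mathbb N}$ put
\[
u_c(x)=1+\sum_{j\geq1}c_j\,8^{-j}(1-\cos x)^j,\qquad g_c=dx^2+u_c(x)^2dy^2 .
\]
This is an analytic metric on $T^2$ with curvature $-u_c''/u_c$. Let $K_j(c)$ be the derivative of order $2j-2$ of the curvature at $x=0$. It is a nonzero multiple of $c_j$ plus a polynomial in $c_1,\dots,c_{j-1}$. So for each $k$, the map $c\mapsto(K_1,\dots,K_k)$ pulls null sets in $\R^k$ back to null sets for the product measure.

If $g_c$ is totally geodesic in a manifold with metric $G'$, then there is an orthonormal pair $v_1,v_2$ with
\begin{equation}\label{eqn:Kj}
K_j(c)=\big(\nabla^{2j-2}_{v_1,\dots,v_1}\Rm_{G'}\big)(v_1,v_2,v_2,v_1)\qquad\text{for all }j .
\end{equation}
Fix a closed Einstein manifold $(Y,G)$ and let $q$ be as above. Choose $k$ larger than $q+1$ plus the dimension of the bundle of orthonormal pairs on $Y$, and choose $r>2k$. As $G'$ ranges over the Einstein metrics near $G$, the right hand sides of \eqref{eqn:Kj} for $j\leq k$ lie in the image of a $C^1$ map from a manifold of dimension less than $k$ to $\R^k$. This image is a null set. So the parameters $c$ arising from this neighborhood of $G$ form a null set.

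There are countably many closed manifolds, and the space of metrics on each is second countable. Hence countably many such neighborhoods contain all closed Einstein metrics, and almost every $g_c$ has the required property.
\end{proof}

\end{document}
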